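# Linear bounds for the minimal mass of a stationary 1-cycle, and spheres without short closed geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian manifold $M^n$ contains a stationary 1-cycle of mass at most $6n\,\mathrm{FillRad}(M^n)\le 3n^2\,\mathrm{vol}(M^n)^{1/n}$, and a stationary geodesic net of length at most $(4n+2)\,\mathrm{FillRad}(M^n)$. The best previously known coefficient of the filling radius was quadratic in $n$. We also prove that linear growth is optimal, both for the filling radius and for the diameter. In particular, there are metrics on $S^n$ for which every closed geodesic is longer than $\frac{n+2}{2}-\delta$ times the diameter.

## 1. Introduction.

A question of M. Gromov ([G], p. 135) asks whether the length $l(M)$ of a shortest closed geodesic on a closed Riemannian manifold $M=M^n$ is at most $c(n)\,\mathrm{vol}(M)^{1/n}$. This question is open for $n\ge 3$, and so is its analogue $l(M)\le\tilde c(n)\,d$ for the diameter $d$. A. Nabutovsky and R. Rotman [NR] proved both inequalities with stationary 1-cycles in place of closed geodesics, deriving the first from a bound in terms of the filling radius. In this paper we determine the order of growth in $n$ of the best constants in their diameter and filling radius inequalities.

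All manifolds are smooth, closed, connected and of dimension $n\ge2$. A *stationary net* is a finite non-empty collection of non-constant geodesic segments, called edges, with the following property: at each point, the outgoing unit tangent vectors of all edge ends located there add up to zero. Loops and repeated edges are allowed. The *length*, or *mass*, is the sum of the lengths of the edges. A stationary net with an even number of edge ends at each point is a *stationary 1-cycle* (an "optimal stationary 1-cycle" in [NR]). Let $\alpha(M)$ and $\beta(M)$ be the infimal lengths of stationary 1-cycles and of stationary nets, respectively. Then
$$\beta(M)\le\alpha(M)\le \min\{2\beta(M),\,l(M)\}.$$

The coefficients of $d$ and of the filling radius in [NR] are of order $(n+2)!$. Rotman [R1] later proved that
$$\beta(M)\le (n+1)\,d,\qquad \beta(M)\le (n+1)(n+2)\,\mathrm{FillRad}(M).$$
To our knowledge these were the best general bounds. The same quadratic factor appears in the recent work of I. Beach [B] on non-compact manifolds.

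Much less was known in the opposite direction. F. Balacheff, C. Croke and M. Katz [BCK] disproved the inequality $l\le 2d$ by a small deformation of the round 2-sphere. O. Alshawa and H. Y. Cheng [AC] constructed 3-spheres of bounded diameter and volume without short sweep-outs, but this does not exclude short closed geodesics. We know of no earlier examples showing that $\tilde c(n)$ must be unbounded.

Let $\mathrm{rad}(M)=\min_p\max_x \mathrm{dist}(p,x)\le d$.

**Theorem 1.** *Let $q\le n$ be the least positive integer such that $\pi_q(M)\ne0$. Then $M$ contains a stationary 1-cycle with at most $3q$ edges and of mass at most $2q\,\mathrm{rad}(M)\le 2qd$. Also, $\beta(M)\le(q+1)\,\mathrm{rad}(M)$.*

**Remark.** The last inequality is essentially that of [R1]. We reprove it in terms of the radius because in this form it turns out to be sharp. The bound $2qd$ was known for geodesic loops [R2], which need not be stationary.

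**Definition** ([G]). Embed $M$ in $L^\infty(M)$ by $x\mapsto d_x=\mathrm{dist}(x,\cdot)$. The *filling radius* $\mathrm{FillRad}(M)$ is the infimum of those $R$ for which the mod 2 fundamental class of $M$ vanishes in the $R$-neighborhood of $M$.

**Theorem A** (Nabutovsky [N], Theorem 1.2). $\mathrm{FillRad}(M)\le \frac n2\,\mathrm{vol}(M)^{1/n}$.

**Theorem 2.** *The manifold $M$ contains a stationary 1-cycle with at most $3n$ edges and of mass at most*
$$6n\,\mathrm{FillRad}(M)\le 3n^2\,\mathrm{vol}(M)^{1/n}.$$
*It also contains a stationary net with at most $2n+1$ edges and of length at most*
$$(4n+2)\,\mathrm{FillRad}(M)\le n(2n+1)\,\mathrm{vol}(M)^{1/n}.$$

**Theorem 3.** *For every $n\ge2$ and $\delta>0$ there are Riemannian manifolds $M_1,M_2$ diffeomorphic to $S^n$ such that*
$$\beta(M_1)>\Big(\frac{n+2}2-\delta\Big)\,\mathrm{diam}(M_1),$$
$$\beta(M_2)>(n+1-\delta)\,\mathrm{rad}(M_2),\qquad \beta(M_2)>(3n+3-\delta)\,\mathrm{FillRad}(M_2).$$
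*The same lower bounds therefore hold for $\alpha$ and $l$.*

Taking suprema over all $M^n$, we obtain
$$\frac{n+2}{2}\le\sup\frac{\alpha}{d}\le 2n,\qquad 3n+3\le\sup\frac{\alpha}{\mathrm{FillRad}}\le 6n,$$
$$\sup\frac{\beta}{\mathrm{rad}}=n+1,\qquad 3n+3\le\sup\frac{\beta}{\mathrm{FillRad}}\le 4n+2 .$$
In particular, if $\tilde c(n)$ exists, then $\tilde c(n)\ge\frac{n+2}2$.

As in [G], [NR] and [R1], we find short stationary nets as obstructions to an impossible extension. Earlier proofs shorten all triangles, or all edges, of an $(n+1)$-simplex at once. We regard its vertices as the corners of a polygon, and never need more than the triangles or edges of one triangulation of this polygon. For cycles this is organized by the cubes of J. F. Adams [Ad]. For nets we use the horizontal visibility graphs of [LLBL].

The spheres in Theorem 3 are smoothed boundaries of an $(n+1)$-simplex whose $n+2$ facets carry hyperbolic metrics of very negative curvature. We show that a short stationary net must pass near the center of every facet. The metrics come from spacelike hypersurfaces in de Sitter space, as do the dual metrics of hyperbolic polyhedra in [HR].

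## 2. Basic definitions.

Parametrize the edges of a stationary net $\Gamma$ by arclength. For every $C^1$ one-form $\omega$ defined near $\Gamma$, the boundary terms cancel, and
$$\int_\Gamma \frac{d}{dt}\,\omega(\dot\gamma)\,dt=0. \tag{1}$$
Taking $\omega=df$, we see that no stationary net lies in the domain of a function $f$ with positive definite Hessian. Applying this to a connected component of a net and to a small ball gives $\beta(M)>0$.

The following spaces are variants of those in [NR]. Fix $L>0$ and an integer $m$ with $3L/\sqrt m<\mathrm{inj}(M)$. A *path* is a sequence $\gamma=(x_0,\dots,x_m)$ with $\mathrm{dist}(x_{j-1},x_j)<\mathrm{inj}(M)$, viewed as an oriented broken geodesic. Put
$$\ell(\gamma)=\Big(m\sum_j \mathrm{dist}(x_{j-1},x_j)^2\Big)^{1/2}.$$
This is at least the length of $\gamma$. A geodesic segment is regarded as a path by dividing it into $m$ equal parts, and then $\ell$ is its length. The paths with $\ell\le 3L$ form a compact space. Let $\mathcal P$ be its quotient in which all constant paths are collapsed to one point.

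A *system* is a finite tuple $c$ of paths, and $\ell(c)$ is the sum of their values of $\ell$. Two systems are *equivalent* if they have the same non-constant paths, counted with multiplicity. For $x\le 3L$ let $\mathcal S_k^x$ be the set of classes with at most $k$ non-constant paths and with $\ell\le x$. It is a closed subset of the $k$-th symmetric power of $\mathcal P$, hence compact and metrizable.

The union of systems defines a continuous, associative and commutative addition. The class $0$ is the only one with $\ell=0$, and the sets $\{\ell<\varepsilon\}$ form a basis of its neighborhoods.

A class $c$ defines an integral 1-current $[c]$, which depends continuously on $c$ in the flat norm. Let $\mathcal Z_k^x\subset \mathcal S_k^x$ be the closed subset where $\partial[c]=0$. We call $c\neq0$ *stationary* if its non-constant paths are equally divided geodesics that form a stationary net. A stationary element of $\mathcal Z^x_k$ is a stationary 1-cycle.

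## 3. A Morse-theoretic lemma for $\mathcal S_k^x$ and $\mathcal Z_k^x$.

The next lemma is a version of Lemma 3 of [NR]. The use of ambient vector fields, in the manner of [P], was suggested in a remark there.

**Lemma 4.** *Let $X$ be $\mathcal S_k^x$ or $\mathcal Z_k^x$, where $x\le L$, and assume that $X$ has no stationary elements. Then the systems whose classes lie in $X$ admit a continuous deformation $D_t$, $t\ge0$, with $D_0=\mathrm{id}$, such that:*

*(a) constant paths stay constant, coinciding endpoints continue to coincide, and equivalent systems stay equivalent;*

*(b) $\ell(D_tc)$ is non-increasing in $t$ and tends to $0$ uniformly in $c$.*

*In particular, $X$ is contractible.*

**Proof.** **3.1. First variation.** For a path put $y_0=y_m=0$ and $y_j=\exp_{x_j}^{-1}x_{j-1}+\exp_{x_j}^{-1}x_{j+1}$ for $0<j<m$. Let $U=(Y,\lambda)$ consist of a smooth vector field on $M$ and a real number. Move each $x_j$ with velocity $Y(x_j)+\lambda y_j$. Applied to all paths of a system, this flow has property (a).

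The derivative of $\ell(\gamma)^2$ along the flow is $O(\ell(\gamma)^2)$, so that of $\ell(\gamma)$ is $O(\ell(\gamma))$. Hence the derivative $\ell'(c;U)$ of $\ell(c)$ is a continuous function of $c\in X$. It is linear in $U$.

If some path of $c$ is not an equally divided geodesic, then $\ell'(c;(0,1))<0$. Otherwise $\ell'(c;(Y,0))=-\sum\langle Y,u\rangle$, where $u$ runs over the outgoing unit vectors at all edge ends. So $c\ne0$ is stationary if and only if $\ell'(c;\cdot)\equiv0$.

**3.2. The deformation.** Fix $\varepsilon>0$. On the compact set $X\cap\{\ell\ge\varepsilon/2\}$, a finite partition of unity gives a continuous choice $U(c)$, with values in a finite-dimensional space, such that $\ell'(c;U(c))\le-2$. By compactness there is $t_0>0$ such that the flow of the fixed pair $U(c)$, started at $c$, decreases $\ell$ at rate at least $1$ up to time $t_0$.

Run this flow for time $t_0\zeta(\ell(c))$, where $\zeta$ is a continuous cutoff equal to $0$ below $\varepsilon/2$ and to $1$ above $\varepsilon$. After finitely many repetitions, $\ell\le\varepsilon$ everywhere. Doing this successively for $\varepsilon=1,\frac12,\frac13,\dots$ defines $D_t$. By (a) it descends to $X$, and by (b) it extends continuously to $t=\infty$ with value $0$. QED.

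**Observation.** By 3.1 and the inequality $\beta(M)>0$, the stationary elements of $\mathcal S_k^x$ or $\mathcal Z_k^x$ form a compact set. So it suffices to prove Theorems 1 and 2 with an arbitrarily small error in the length.

## 4. Almgren correspondence and two extension results.

Let $T$ be a smooth triangulation of $M$ whose simplices have diameter at most $\delta$, where $\delta$ is sufficiently small in terms of $M$. Let $1\le q\le n$, and let $W$ be a finite simplicial complex of dimension at most $q+1$ containing the $q$-skeleton $T^q$.

Assume that each vertex of $W$ is assigned a point of $M$, denoted by the same letter, and that the vertices of $T$ are assigned themselves. Order the vertices of $W$ linearly. For each edge $vw$ with $v<w$ choose a minimizing geodesic $e_{vw}$ from $v$ to $w$. Lengths of edges of $W$ will mean lengths of these geodesics.

**Proposition 5.** *Suppose that all edges of $W$ have length at most $P/2$, all triangles have perimeter at most $P$, and $\mathcal Z_{3q}^{L}$ has no stationary elements for $L=qP$. Then every $q$-cycle of $T$ over $\mathbb Z$ or $\mathbb Z_2$ that bounds in $W$ also bounds in $M$.*

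A set of edges of a simplex of $W$ is *non-crossing* if it contains no two edges $vw$, $v'w'$ with $v<v'<w<w'$. Such edges are sides or non-crossing diagonals of a polygon with at most $q+2$ corners. So there are at most $2q+1$ of them.

**Proposition 6.** *Suppose that every non-crossing set of edges of a simplex of $W$ has total length at most $L$, and that $\mathcal S_{2q+1}^L$ has no stationary elements. Then there is a map $W\to M$ whose restriction to $T^q$ is homotopic to the inclusion. In particular, the conclusion of Proposition 5 holds.*

**Proof of Proposition 5.** We use two standard facts ([FF]; see also §1 of [A]). First, the complex $\mathbf I_*(M)$ of integral currents computes the homology of $M$. Second, a cycle of positive dimension and sufficiently small flat norm bounds an integral current whose mass is at most $C(M)$ times that norm.

**4.1. Cubes of systems.** For each simplex $\sigma=[v_0,\dots,v_k]$ of $W$, with $v_0<\dots<v_k$ and $k\ge1$, we construct a continuous family $G_\sigma(t_1,\dots,t_{k-1})$ of classes, parametrized by $[0,1]^{k-1}$. Each class will have at most $3k-2$ non-constant paths, and
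$$\partial[G_\sigma]=v_k-v_0,\qquad \ell(G_\sigma)\le (k-1)P+\mathrm{dist}(v_0,v_k).$$

For $k=1$ take $G_\sigma=e_{v_0v_1}$. For $k\ge2$ and $0<i<k$ prescribe, following [Ad],
$$G_\sigma|_{t_i=0}=G_{\partial_i\sigma},\qquad G_\sigma|_{t_i=1}=G_{\sigma'}(t_1,\dots,t_{i-1})+G_{\sigma''}(t_{i+1},\dots,t_{k-1}).\tag{2}$$
Here $\partial_i\sigma$ omits $v_i$, while $\sigma'=[v_0,\dots,v_i]$ and $\sigma''=[v_i,\dots,v_k]$.

These prescriptions agree on intersections of faces. Indeed, by induction each of them amounts to deleting the vertices with $t_j=0$, cutting at the vertices with $t_j=1$, and adding the families of the pieces. So (2) defines a family $B$ on the boundary of the cube, with at most $3k-4$ non-constant paths.

Let $e=e_{v_0v_k}$, and let a bar denote reversal of orientation. On a face $t_i=0$,
$$\ell(B+\bar e)\le(k-2)P+2\ell(e)\le(k-1)P.$$
On a face $t_i=1$,
$$\ell(B+\bar e)\le(i-1)P+(k-i-1)P+\mathrm{perimeter}(v_0v_iv_k)\le(k-1)P.$$
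Thus $B+\bar e$ takes values in $\mathcal Z_{3k-3}^{(k-1)P}$, which is contractible by Lemma 4.

Let $e_s$ be the initial fraction $s$ of $e$. The homotopy $B+e_s+\overline{e_s}$ joins $B$ to $(B+\bar e)+e$. Now contract $B+\bar e$, keeping $e$ fixed. This null-homotopy of $B$ defines $G_\sigma$ on the whole cube, with the required bounds.

If $\sigma\subset T^q$, we contract $B+\bar e$ by sliding all break points radially to $v_0$. On a small ball this does not increase distances. By induction, $G_\sigma$ is then supported in every small convex ball containing the vertices of $\sigma$.

**4.2. From cubes to chains.** This step follows Almgren [A]. Subdivide all cubes into cubes of side $1/s$, with $s$ a large integer. We define homomorphisms $A_\sigma$ from the cellular $j$-chains of the cube of $\sigma$ to $\mathbf I_{j+1}(M)$ such that:

- $A_\sigma(t)=[G_\sigma(t)]$ for each vertex $t$;
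- $\partial A_\sigma=A_\sigma\partial$ on cells of positive dimension;
- the flat norms of the images of these cells tend to $0$ uniformly as $s\to\infty$.

We use induction on $k$. On the face $t_i=0$ take $A_{\partial_i\sigma}$. On the face $t_i=1$ take $A_{\sigma'}\pi'_*+A_{\sigma''}\pi''_*$, where $\pi',\pi''$ are the projections to the two factors. These choices have the three properties, and they agree on intersections for the same reason as (2).

Treat the remaining cells $\kappa$ of positive dimension in order of increasing dimension. The current $A_\sigma(\partial\kappa)$ is a cycle of small flat norm. For $\dim\kappa=1$ this follows from the uniform continuity of $G_\sigma$, and otherwise from the induction hypothesis. Let $A_\sigma(\kappa)$ be a filling of small mass. If $\sigma\subset T^q$, use instead the geodesic cone from $v_0$. Coning is continuous in the flat norm, and it preserves convex balls containing $v_0$.

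Let $\Phi(\sigma)$ be the image of the whole cube under $A_\sigma$, and let $\Phi(v)=v$ for vertices. The boundary of the cube is
$$\sum_{i=1}^{k-1}(-1)^i\big(\{t_i=0\}-\{t_i=1\}\big).$$
The face $t_i=0$ is sent to $\Phi(\partial_i\sigma)$. For $k\ge3$, the faces $t_1=1$ and $t_{k-1}=1$ are sent to $\Phi(\partial_0\sigma)$ and $\Phi(\partial_k\sigma)$. The other faces $t_i=1$ are sent to $0$, since both projections lower their dimension. For $k=2$, the point $t_1=1$ is sent to $\Phi(\partial_0\sigma)+\Phi(\partial_2\sigma)$. Hence $\Phi:C_*(W)\to\mathbf I_*(M)$ is a chain map.

**4.3. Conclusion.** Let $\iota:C_*(T)\to\mathbf I_*(M)$ be the natural map. For $\sigma\subset T^q$, both $\Phi(\sigma)$ and $\iota(\sigma)$ are supported within distance $\delta$ of $v_0$. Coning inductively in balls of radius $(k+1)\delta$ gives a chain homotopy between $\Phi$ and $\iota$ on $C_*(T^q)$. So if $z$ bounds in $W$, then $\iota(z)$ is a boundary.

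The map $\iota$ induces an isomorphism in homology. Since both complexes are torsion-free, it also does so modulo 2. QED.

**Proof of Proposition 6.** Let $x_v$ be the barycentric coordinates of $x\in W$. Put $t_*=\frac1{2(n+2)}$ and $\kappa=\frac{t_*}{n+3}$. For an edge $vw$ with $v<w$, let $\theta_{vw}(x)$ be the number
$$\kappa^{-1}\Big(\min(x_v,x_w)-\max_{v<u<w}x_u\Big)$$
truncated to $[0,1]$. An empty maximum is $0$.

Let $c(x)$ be the system consisting of a constant path at each vertex of $W$ and the initial fraction $\theta_{vw}(x)$ of each $e_{vw}$. It depends continuously on $x$.

The edges with $\theta_{vw}(x)>0$ belong to the smallest simplex containing $x$. They are non-crossing, since a crossing $v<v'<w<w'$ would give both $x_{v'}<x_w$ and $x_w<x_{v'}$. So the class of $c(x)$ lies in $\mathcal S^L_{2q+1}$.

At most $n+2$ coordinates of $x$ are positive. Hence one of the intervals $(j\kappa,(j+1)\kappa)$, $0\le j\le n+2$, contains none of them. If $v<w$ are consecutive among the vertices with coordinate at least $(j+1)\kappa$, then $\theta_{vw}(x)=1$. Consequently all vertices with $x_v>t_*$ are connected by complete edges of $c(x)$.

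Let $p_v(x,t)$ be the position in $D_tc(x)$ of the constant path that started at $v$. By Lemma 4(a), the points $p_v(x,t)$ with $x_v>t_*$ are within distance $\ell(D_tc(x))$ of one another.

Embed $M$ in a Euclidean space. Whenever $\ell(D_tc(x))$ is small, define $f_t(x)$ by averaging these points with weights proportional to $(x_v-t_*)_+$ and projecting to $M$. The weights do not all vanish, because some $x_v\ge2t_*$.

For large $t$ the map $f_t$ is defined on all of $W$. On $T^q$ it is defined for all $t\ge0$, since there $\ell\le(2q+1)\delta$. Finally, $f_0$ is close to the inclusion of $T^q$, and hence homotopic to it. QED.

## 5. Proofs of Theorems 1 and 2.

**Proof of Theorem 1.** If $q=1$, it is classical that a shortest non-contractible closed geodesic has length at most $2\,\mathrm{rad}(M)$. Let $q\ge2$. Then $H_q(M;\mathbb Z)\ne0$ by the Hurewicz theorem.

Let $W$ be the cone over $T^q$, and assign to its apex a point realizing $\mathrm{rad}(M)$. Every $q$-cycle bounds in $W$, so the conclusions of Propositions 5 and 6 are false. Their length assumptions hold with
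$$P=2\,\mathrm{rad}(M)+\delta\qquad\text{and}\qquad L=(q+1)\,\mathrm{rad}(M)+(2q+1)\delta,$$
respectively. So the corresponding spaces contain stationary elements. Let $\delta\to0$. QED.

**Proof of Theorem 2.** Put $R=\mathrm{FillRad}(M)$ and $q=n$. Let $W$ have the same vertices as $T$. Its simplices are all sets of at most $n+2$ vertices of diameter at most $2R+5\delta$.

The mod 2 fundamental cycle of $T$ bounds in $W$, by the following standard argument from [G], §1.2. Fill it by a singular chain in the $(R+\delta)$-neighborhood of $M$, and subdivide this chain into simplices of diameter at most $\delta$. Move each vertex to a vertex of $T$ at distance at most $R+2\delta$. For a point of $M$, choose a vertex of the smallest simplex of $T$ containing it. The result is a chain in $W$ whose boundary is the fundamental cycle.

So the conclusions of Propositions 5 and 6 are again false. Their length assumptions hold with $P=3(2R+5\delta)$ and $L=(2n+1)(2R+5\delta)$, respectively. Let $\delta\to0$ and apply Theorem A. QED.

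## 6. Proof of Theorem 3.

**Proposition 7.** *Let $N=n+2$, and let $\rho_1,\dots,\rho_N,\delta$ be positive. There are a Riemannian metric on $S^n$ and points $c_1,\dots,c_N$ such that:*

*(a) the balls $B(c_i,\rho_i+\delta)$ cover $S^n$, and any $N-1$ of them have a common point;*

*(b) every stationary net has length at least $2(\rho_1+\dots+\rho_N)-\delta$.*

**Proof of Theorem 3 assuming Proposition 7.** For $M_1$ take all $\rho_i=1$. Then $\mathrm{diam}(M_1)\le4+4\delta$ and $\beta(M_1)\ge2(n+2)-\delta$.

For $M_2$ take $\rho_1=\dots=\rho_{n+1}=1$ and $\rho_N=\delta$. Then $\beta(M_2)\ge2(n+1)$. Since $\mathrm{dist}(c_N,c_i)\le1+3\delta$, we have $\mathrm{rad}(M_2)\le2+4\delta$.

Let $p$ be a common point of the first $n+1$ balls. Let $y_i$ lie one third of the way from $c_i$ to $p$ along a minimizing geodesic. Put $Y=\{y_1,\dots,y_{n+1},c_N\}$ and $R=\frac23+2\delta$. Then $\mathrm{diam}\,Y\le2R$, and every $x\in M_2$ is within $2R$ of some $y\in Y$.

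By a lemma of Katz [K], this implies $\mathrm{FillRad}(M_2)\le R$. Indeed, $f=R+\mathrm{dist}(Y,\cdot)$ is within $R$ of $d_y$ for every $y\in Y$. The homotopy $\min(\max(f,d_x-t),d_x+t)$ contracts $M_2$ to $f$. It stays within $R$ of $d_x$ for $t\le R$, and within $R$ of $d_y$ for $t\ge R$.

As $\delta\to0$, the resulting lower bounds for the three ratios tend to $\frac{n+2}2$, $n+1$ and $3n+3$. QED.

**Proof of Proposition 7.** We first choose a small $\varepsilon>0$, and then $\eta>0$ small in terms of $\varepsilon$. Constants $C$ and $O(\cdot)$ depend only on $n$ and the $\rho_i$. Constants $C_\varepsilon$ may also depend on $\varepsilon$, but not on $\eta$. The symbol $o(1)$ refers to $\eta\to0$ with $\varepsilon$ fixed. Dot products and $|\cdot|$ are Euclidean. Put
$$\varepsilon_i=\varepsilon\rho_i,\qquad \Lambda=\varepsilon\log(1/\varepsilon),\qquad L=2\Lambda\sum_i\rho_i .$$

**6.1. A simplex with hyperbolic facets.** Let $\Pi=\{x\in\mathbb R^N:\sum x_j=1\}$ and $\mathbf 1=(1,\dots,1)$. Consider the regular $(n+1)$-simplex
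$$\Delta=\{x\in \Pi: x_j\le1\text{ for all }j\}.$$
Its facet $F_i=\Delta\cap\{x_i=1\}$ is centered at the basis vector $e_i$. Its inradius is $r_0=\sqrt{1-1/N}$.

Define $r>0$ by $\sum_i\sqrt{r^2+\varepsilon_i^2}=Nr_0$. Any positive numbers with sum $Nr_0$ are the distances from some point of $\Delta$ to the facet hyperplanes. Let $\xi$ be the point with distances $\sqrt{r^2+\varepsilon_i^2}$, and let $c_i$ be its orthogonal projection to $F_i$. Then
$$r^2=1-\tfrac1N+O(\varepsilon^2),\qquad \xi=\tfrac1N\mathbf 1+O(\varepsilon^2),\qquad c_i=e_i+O(\varepsilon^2).$$

Define
$$h(x)=\sqrt{|x-\xi|^2-r^2},\qquad g=|dx|^2-dh^2 .$$
On $F_i$ we have $h^2=|x-c_i|^2+\varepsilon_i^2$. So $(F_i,g)$ is a domain in the hyperboloid model of the hyperbolic space of curvature $-\varepsilon_i^{-2}$. The straight segment from $c_i$ to $x\in F_i$ is a geodesic of length
$$\varepsilon_i\operatorname{arsinh}\big(|x-c_i|/\varepsilon_i\big)\le\rho_i\Lambda+C\varepsilon.\tag{3}$$

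**6.2. Smoothing.** Fix a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,-1]$, $\chi'>0$ on $(-1,\infty)$, and $\chi(0)=1$. Put
$$M_\eta=\Big\{x\in \Pi:\ \sum_j\chi\big((x_j-1)/\eta\big)=1\Big\}.$$
This is the boundary of a convex body that lies in $\Delta$ and contains $\Pi\cap\{\max x_j\le1-\eta\}$. In the region where $x_j\le1-\eta$ for all $j\ne i$, it coincides with $F_i$.

At $x\in M_\eta$ let $w$ be the gradient in $\mathbb R^N$ of the defining function, rescaled so that $\sum w_j=1$. Then
$$w_j\ge0,\qquad w_j=0\ \text{ unless }\ 1-\eta<x_j\le1.\tag{4}$$
Some $x_j$ is at most $1/N$, so some $w_j$ vanishes. Hence $\nu=w-\frac1N\mathbf 1\ne0$, and $M_\eta$ is a smooth $n$-sphere with outer normal $\nu$ in $\Pi$.

Let $p=(x-\xi)\cdot\nu/|\nu|$ be the distance from $\xi$ to the tangent plane at $x$. By convexity $p\ge\min_i\sqrt{r^2+\varepsilon_i^2}-2\eta$. Therefore
$$\varepsilon^2/C\le p^2-r^2\le h^2\le C.$$
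A tangent vector $v$ satisfies $|h\,dh(v)|=|(x-\xi)\cdot v|\le\sqrt{|x-\xi|^2-p^2}\,|v|$. Consequently
$$\frac{p^2-r^2}{h^2}\,|v|^2\le g(v,v)\le|v|^2.\tag{5}$$
Thus $g$ is a Riemannian metric on $M_\eta$. The required metric will be $\Lambda^{-2}g$.

The radial projection $\pi:\partial\Delta\to M_\eta$ from $\xi$ is $C$-Lipschitz. It fixes the segment from $c_i$ to any point of $F_i$, except for a final piece of Euclidean length at most $C\eta$. By (3) and (5), $\pi(F_i)$ lies within $g$-distance $\rho_i\Lambda+C\varepsilon$ of $c_i$. Any $N-1$ facets share a vertex, so (a) follows for small $\varepsilon$.

Part (b) will follow from the next assertion.

**Claim.** *There is $C_0=C_0(n,\rho_1,\dots,\rho_N)$ such that, for small $\varepsilon$ and then sufficiently small $\eta$, every stationary net of length at most $L$ in $(M_\eta,g)$ meets each of the sets $\{|x-e_i|<C_0L\}$.*

The constant $C_0$ is specified in 6.6. Suppose that the Claim fails for some small $\varepsilon$. Then for a sequence $\eta\to0$ there are such nets $\Gamma_\eta$ missing $\{|x-e_i|<C_0L\}$, with the same index $i$. Repeating all edges the same number of times, we may assume that their lengths lie in $[L/2,L]$. Integrals without a domain are taken over $\Gamma_\eta$ with respect to $g$-arclength $t$.

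**6.3. The geodesic equation.** The map $x\mapsto(x,h(x))$ embeds $M_\eta$ isometrically in the Minkowski space $\Pi\times\mathbb R$. The normal space is spanned by $(x-\xi,h)$ and $(\nu,0)$. So along each edge there are functions $a,b$ such that
$$\ddot x=a(x-\xi)-b\nu,\qquad \ddot h=ah .$$

Differentiating $|x-\xi|^2-h^2=r^2$ twice gives
$$b\,p|\nu|=1+ar^2.\tag{6}$$
Convexity gives $\ddot x\cdot\nu\le0$, that is, $ap\le b|\nu|$. Together with (6) this yields $a(p^2-r^2)\le1$. By (4),
$$p|\nu|=(x-\xi)\cdot w=1-\tfrac1N+O(\varepsilon^2)=r^2+O(\varepsilon^2).$$
It follows that
$$a\le C\varepsilon^{-2},\qquad b\le C\varepsilon^{-2},\qquad |b-a|\le C(1+\varepsilon^2|a|).\tag{7}$$

By (1) with $\omega=dh$, we have $\int ha=0$. This turns the one-sided bound on $a$ into integral bounds:
$$\int h|a|=2\int ha_+\le C\varepsilon^{-2}L,\qquad \int\big(|a|+|b|+|\ddot x|\big)\le C_\varepsilon.\tag{8}$$

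Put $\psi_0=1/h$. For $1\le j\le N$ put $\psi_j=x_j/h$ and $k_j=b/N-a\xi_j$. The geodesic equation gives
$$\frac d{dt}(h^2\dot\psi_j)=h(k_j-bw_j),\qquad \frac d{dt}(h^2\dot\psi_0)=-ha=\sum_{j=1}^N h(k_j-bw_j).\tag{9}$$
By (7), $|k_j|\le C(1+\varepsilon^2|a|)$. So (8) implies
$$\int h|k_j|\le CL.\tag{10}$$

**6.4. The limit of the nets has mass on $F_i$.** From (1), (9) and $\int ha=0$ we get $\int hbw_j=\frac1N\int hb$ for every $j$. Hence $\int hb\,(\xi\cdot w)=\frac1N\int hb$.

Multiply (6) by $h$ and integrate. Since $|x\cdot w-1|\le\eta$, the bound (8) gives $(1-\frac1N)\int hb=\int h+o(1)$. Therefore
$$\int hbw_i=\frac1{N-1}\int h+o(1).$$
The right side is at least $1/C_\varepsilon$. The integrand on the left is at most $C_\varepsilon$ by (7), and it vanishes unless $x_i>1-\eta$. So
$$\text{length}\big(\Gamma_\eta\cap\{x_i\ge1-\eta\}\big)\ge1/C_\varepsilon.\tag{11}$$

Regard $\Gamma_\eta$ as a rectifiable 1-varifold $V_\eta$ in Euclidean space, with weight measure $|\dot x|^2dt$. By (5), its density with respect to Euclidean length is at least $|\dot x|\ge1$, and its mass is at most $C_\varepsilon$. By (1), its first variation in the direction of a vector field $Y$ is
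$$\int\dot x\cdot DY(\dot x)=-\int Y\cdot\ddot x.$$
By (8), this is at most $C_\varepsilon\sup|Y|$.

We now use Allard's compactness theorem ([Al]; [S], Theorem 42.7): *a sequence of rectifiable varifolds with density at least $1$ almost everywhere, and with uniformly bounded masses and first variations, has a subsequence converging to a rectifiable varifold with density at least $1$ almost everywhere.*

Let $V$ be such a limit. It is given by a rectifiable set $E\subset\partial\Delta$, with Euclidean unit tangent $\tau$, and a measure $\mu=\theta\,\mathcal H^1|_E$ with $\theta\ge1$. For every continuous field $Q$ of quadratic forms,
$$\int Q(\dot x)\longrightarrow\int_EQ(\tau)\,d\mu.$$
By (11), $\mu(F_i)>0$.

**6.5. The limit is almost radial.** Let $\varphi:\mathbb R\to\mathbb R$ be smooth, with $\varphi'\ge0$ of compact support and of integral $1$. Consider the one-form and the quadratic form
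$$\omega=h^2\Big(\sum_{j=1}^N\varphi(\psi_j)\,d\psi_j-\varphi(\psi_0)\,d\psi_0\Big),\qquad Q=h^2\Big(\sum_{j=1}^N\varphi'(\psi_j)\,d\psi_j^2-\varphi'(\psi_0)\,d\psi_0^2\Big).$$
By (1) and (9),
$$\int Q(\dot x)=-\sum_{j=1}^N\int h(k_j-bw_j)\big(\varphi(\psi_j)-\varphi(\psi_0)\big).$$
The terms with $k_j$ contribute at most $CL$ by (10). Where $w_j\ne0$ we have $|\psi_j-\psi_0|\le\eta/h$, so by (8) the terms with $w_j$ are $o(1)$ for fixed $\varphi$. Hence
$$\int_EQ(\tau)\,d\mu\le CL,$$
where $C$ does not depend on $\varphi$.

At almost every point of $E\cap F_l$ the vector $\tau$ is tangent to $F_l$. Since $\psi_l=\psi_0$ on $F_l$, the negative term of $Q$ cancels there:
$$Q(\tau)=h^2\sum_{j\ne 0,l}\varphi'(\psi_j)\,d\psi_j(\tau)^2\ge0 .$$
We may therefore keep just one facet and one term. For $j\ne 0,i$, the area formula and $\theta\ge1$ give
$$\int_{\mathbb R}\varphi'(y)\sum_{x\in E\cap F_i,\ \psi_j(x)=y}h^2|d\psi_j(\tau)|\;dy\le CL .$$

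As $\varphi$ is arbitrary, the inner sum is at most $CL$ for almost every $y$. So $\psi_j$ maps the set where $h^2|d\psi_j(\tau)|>CL$ into a null set. By the area formula this set is itself null. Thus $|h\tau_j-x_j\,dh(\tau)|\le CL$ almost everywhere on $E\cap F_i$.

Write $z=x-e_i$ on $F_i$. Since $z_i=\tau_i=0$, we conclude that
$$|h\tau-dh(\tau)\,z|\le\lambda:=C_1L\qquad\text{a.e. on }E\cap F_i,\tag{12}$$
where $C_1$ depends only on $n$ and the $\rho_j$.

Almost everywhere on $E\cap F_i\cap F_j$, $j\ne i$, we have $\tau_j=0$ and $z_j=1$. There (12) gives first $|dh(\tau)|\le\lambda$ and then $h\le C\lambda$. But $h\ge|x-c_i|\ge\frac12$ on $\partial F_i$, while $\lambda\to0$ as $\varepsilon\to0$. So $\mu(\partial F_i)=0$ for small $\varepsilon$. By 6.4, the compact set $S=F_i\cap\operatorname{supp}\mu$ contains an interior point of $F_i$.

**6.6. End of the proof of the Claim.** Take $C_0=8NC_1$. By assumption $|z|\ge8N\lambda$ on $S$, and hence $h\ge4N\lambda$ on $S$.

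For $s\ge3$ put $u(z)=\big(\sum_j(z_j)_+^s\big)^{1/s}$. Away from $z=0$ this function is $C^2$ on $F_i$, with $du(z)=u$ and $|du|\le1$. Since $\sum z_j=0$, we also have $u\ge\max z_j\ge|z|/N$. Using (12) twice, we find that almost everywhere on $S$
$$h\,|du(\tau)|\ge u\,|dh(\tau)|-\lambda\ge\frac{h-\lambda}N-\lambda\ge\frac h{2N}.\tag{13}$$

On $\partial F_i$ we have $u\ge1$. Since $S$ contains an interior point, we can choose $s$ so large that $u_0=\min_Su<1$. For small $\kappa>0$ put $v=(u_0+\kappa-u)_+$ and $f=v^3$.

The support of $f$ is a compact subset of the interior of $F_i$. So for small $\eta$ the function $f$ extends by zero to $M_\eta$, and it is $C^2$ near $\Gamma_\eta$. Apply (1) to $df$ and pass to the limit:
$$\int_S 3v\,\big(2\,du(\tau)^2-v\,\nabla^2_gu(\tau,\tau)\big)\,d\mu=0 .$$
On $S$ we have $v\le\kappa$. By (13), the expression in parentheses is therefore positive almost everywhere once $\kappa$ is small. Moreover, $v>0$ near a point of $S$ where $u=u_0$, hence on a set of positive measure. This contradiction proves the Claim.

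**6.7. The length of a stationary net.** Let $\Gamma$ be a stationary net of length at most $L$. By the Claim, for each $i$ it contains a point $y_i\in F_i$ with $|y_i-c_i|\le2C_0L$.

The sets $\{x\in F_i:|x-c_i|\le\frac12\}$ are disjoint hyperbolic balls in $M_\eta$. By (3), the $i$-th of them contains the ball about $y_i$ of radius
$$R_i=\varepsilon_i\Big(\operatorname{arsinh}\frac1{2\varepsilon_i}-\operatorname{arsinh}\frac{2C_0L}{\varepsilon_i}\Big)=\rho_i\Lambda-O\big(\varepsilon\log\log(1/\varepsilon)\big).$$

We finish with the usual monotonicity argument. The hyperbolic distance $\varrho$ from $y_i$ is convex along geodesics. Integrate $\ddot\varrho\ge0$ over $\Gamma\cap\{0<\varrho<t\}$ and use stationarity. For almost every $t<R_i$, the sum of the outward derivatives of $\varrho$ at $\Gamma\cap\{\varrho=t\}$ is at least the number of arcs issuing from $y_i$, which is at least two.

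Hence $\Gamma$ has length at least $2R_i$ in the $i$-th ball, and total length at least $2\sum R_i$. Since $R_i/\Lambda\to\rho_i$ as $\varepsilon\to0$, part (b) holds for the metric $\Lambda^{-2}g$. QED.

**Remark.** The ratios in Theorem 3 are bounded in each fixed dimension, so the existence of $c(n)$ and $\tilde c(n)$ for closed geodesics is not decided here. Nor do we claim that the volume bounds in Theorem 2 have the optimal order. Round spheres show that their constants must grow at least like $\sqrt n$, and Theorem 2 lowers the known upper bound from order $n^3$ to order $n^2$.
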